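\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,hyperref}

\numberwithin{equation}{section}

\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Conjecture}[equation]{Conjecture}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}

\theoremstyle{remark}
\newtheorem*{Remark}{Remark}
\newtheorem{Question}[equation]{Question}

\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\col}{\,{:}\,}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}

\title[Rich lines and varieties of bounded degree]{On rich lines, varieties of bounded degree, and the conjecture of Dvir and Gopi}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if $n$ points in $\C^d$ span at least $K(n^2/r^{d+1}+n/r)$ lines with $r$ or more points each, where $K$ depends only on $d$, then for some $1<e<d$ at least $n/r^{d-e}$ of the points lie on an $e$-dimensional variety whose degree is bounded in terms of $e$. Dvir and Gopi conjectured this with an affine subspace in place of the variety, and we show that their conjecture fails for every $d\ge4$. We also obtain an incidence bound of Guth--Katz type in every dimension and answer a question of Hablicsek and Scherr. The proof is algebraic and works in large positive characteristic as well.
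\end{abstract}
\maketitle

\section{Introduction}

Fix a set $P$ of $n$ points in $d$-dimensional space and an integer $r\ge 2$. A line is \emph{$r$-rich} if it passes through at least $r$ points of $P$. We ask what $P$ must look like if it has many $r$-rich lines.

In the plane, the number of rich lines is controlled by the theorem of Szemer\'edi and Trotter, whose complex version is due to T\'oth and to Zahl.

\begin{Theorem}[\cite{SzeTro,Tot,Zah1}]
A set of $n$ points in $\C^2$ has $O(n^2/r^3+n/r)$ lines that are $r$-rich.
\end{Theorem}

A $d$-dimensional grid has about $n^2/r^{d+1}$ rich lines when $r$ is small compared with $n^{1/d}$. One can do better with a union of $e$-dimensional grids, each having many more than $n/r^{d-e}$ points. Dvir and Gopi proposed that concentration on flats (affine subspaces) is the only way to do better.

\begin{Conjecture}[\cite{DviGop}]\label{conj}
For every $d$ there are $K,N>0$ with the following property. If $n$ points in $\C^d$ have at least
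\[K\left(\frac{n^2}{r^{d+1}}+\frac nr\right)\]
$r$-rich lines, then for some $1<e<d$ there is an $e$-flat containing at least $Nn/r^{d-e}$ of the points.
\end{Conjecture}

They observed that in $\R^3$ this follows from the work of Guth and Katz \cite{GutKat}. In $\R^4$, a theorem of Sharir and Solomon \cite{ShaSol} gives it up to a factor $2^{O(\sqrt{\log n})}$, provided quadrics are allowed along with hyperplanes. Dvir and Gopi therefore raised the possibility that flats have to be replaced by varieties of bounded degree \cite[Section 1.1]{DviGop}.

For general $d$, Dvir and Gopi showed that $Kn^2/r^d$ rich lines force $\Omega(n/r^{d-2})$ points into a hyperplane. Hablicsek and Scherr reached the conjectured threshold over the reals by polynomial partitioning.

\begin{Theorem}[\cite{HabSch}]\label{thm:hs}
For every $d$ there are $K,N>0$ with the following property. If $n$ points in $\R^d$ have at least $Kn^2/r^{d+1}$ lines that are $r$-rich, then $4n^2/r^{d+1}$ of these lines lie in a hypersurface of degree at most $r/4$, and $Nn/r^{d-1}$ of the points lie in a hyperplane.
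\end{Theorem}

They asked whether the first conclusion holds over $\C$ and over prime fields. Zahl \cite{Zah2} proved the second conclusion over $\C$ with $n^{2+\epsilon}$ in place of $n^2$ in the hypothesis. Walsh \cite{Wal} later proved a sharp incidence bound in $\R^d$ in terms of the concentration of the lines on varieties of all dimensions and of arbitrarily large degree. Very recently Lewko \cite{Lew} proved a Szemer\'edi--Trotter theorem over arbitrary fields (see also \cite{MiaXie,Two,TwoPage}), and Pham, Shen, Tran and Xue \cite{PSTX} obtained a bound of Guth--Katz type in three dimensions over $\C$ and in large characteristic.

In this paper we prove the bounded degree form of Conjecture \ref{conj} in every dimension, with no loss, and we disprove its original form for every $d\ge4$.

\section{Main results}

Throughout, $d\ge2$, the field $\F$ is algebraically closed, and $p$ is its characteristic, with the convention that $p=\infty$ in characteristic zero. Implied constants depend only on $d$. We call an irreducible variety of dimension $e$ \emph{admissible} if its degree is at most $(e+1)^{e+1}$ and, in case $e\le2$, it is a flat.

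\begin{Theorem}\label{thm:main}
For every $d$ there is a constant $K$ with the following property. Let $P$ be a set of $n$ points in $\F^d$, let $L$ be a set of $r$-rich lines, and assume that $p\ge K(n/r^{d-1}+r)$. If
\[\abs L\ge K\left(\frac{n^2}{r^{d+1}}+\frac nr\right),\]
then for some $1<e<d$ there is an admissible variety of dimension $e$ containing at least $n/r^{d-e}$ points of $P$.
\end{Theorem}

In particular Conjecture \ref{conj} holds for $d=3$. In higher dimensions flats do not suffice, and the conjecture fails by a power of $n$.

\begin{Theorem}\label{thm:counter}
Let $d\ge4$ and $k\ge2$ be integers, and put $r=8k^7$ and $n=r^d$. There is a set of $n$ points in $\R^d$ with at least
\[\frac{k}{288}\left(\frac{n^2}{r^{d+1}}+\frac nr\right)\]
$r$-rich lines, such that for $1<e<d$ every $e$-flat of $\C^d$ contains at most $\frac dk\cdot\frac{n}{r^{d-e}}$ of the points.
\end{Theorem}

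The example is built from lattice points on a quadric in $\R^4$. Solomon and Zhang \cite{SolZha} used a configuration of this kind to show that quadrics cannot be omitted from the incidence theorem of \cite{ShaSol}.

Theorem \ref{thm:main} comes from a more precise statement. For real $k,r>0$, a \emph{$(k,r)$-configuration} is a pair $(P,L)$ of non-empty finite sets of points and lines such that every point of $P$ is on at least $k$ lines of $L$ and every line of $L$ contains at least $r$ points of $P$. It \emph{contains} $(P',L')$ if $P'\subseteq P$ and $L'\subseteq L$.

\begin{Theorem}\label{thm:structure}
For every $d$ there is $c>0$ with the following property. Let $r\ge2$ and $kr\le p$. Then every $(k,r)$-configuration in $\F^d$ contains a $(ck,cr)$-configuration $(P',L')$ whose lines lie in an admissible variety of some dimension $1\le e\le d$, and for which
\[\abs{P'}\ge ckr^e\qquad\text{and}\qquad\abs{L'}\ge ck^2r^{e-1}.\]
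\end{Theorem}

\begin{Remark}
Both lower bounds are attained, up to constants, by $e$-dimensional grids. The condition $kr\le p$ also has the right order. Indeed, for $k,r\le p$ the set $\{1,\dots,r\}^{d-1}\times\F_p$ forms a $(k,r)$-configuration with the lines that meet it and have direction $(1,0,\dots,0,a)$, $a\in\F_p$. An admissible variety of dimension $e$ contains only $O(r^{e-1}p)$ of its points.
\end{Remark}

Theorem \ref{thm:structure} can be rewritten as a pair of upper bounds.

\begin{Theorem}\label{thm:bounds}
Let $\F$ have characteristic zero, let $P$ be a set of $n$ points, and let $L$ be a finite set of lines in $\F^d$. Suppose that every admissible variety of dimension $e$ contains at most $n_e$ points of $P$ and at most $l_e$ lines of $L$. Then the number of $r$-rich lines of $P$ is
\[O\left(\frac nr+\sum_{e=2}^d\frac{n\,n_e}{r^{e+1}}\right),\]
and the number of incidences between $P$ and $L$ is
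\[O\left(n+\abs L+\sum_{e=2}^d n^{\frac2{e+1}}\abs L^{\frac{e-1}{e+1}}\,l_e^{\frac1{e+1}}\right).\]
\end{Theorem}

For $d=3$ the second estimate is the Guth--Katz bound. In general it has the exponents of Walsh's bound \cite{Wal} for lines in $\R^d$, but it holds over $\C$ and involves only varieties of bounded degree.

We can also answer the question of Hablicsek and Scherr, and remove the $\epsilon$ from Zahl's theorem.

\begin{Theorem}\label{thm:question}
For every $d$ there are $K,N>0$ with the following property. Let $\F$ have characteristic zero, and let $L$ be a set of at least $Kn^2/r^{d+1}$ lines that are $r$-rich for a set of $n$ points in $\F^d$. Then at least half of the lines lie in a hypersurface of degree at most $r/4$, and at least $Nr^2\abs L/n\ge n/r^{d-1}$ of the points lie in a hyperplane.
\end{Theorem}

\begin{Remark}
Over prime fields the answer is negative. Given $K$, fix $r$ with $r^{d-1}\ge K$, and let $P=\{1,\dots,r\}\times\F_p^{d-1}$. The $p^{2d-2}$ lines of $\F_p^d$ on which $x_1$ is not constant are $r$-rich, and $p^{2d-2}=r^{d-1}\cdot n^2/r^{d+1}$. A hypersurface of degree at most $r/4$ has at most $rp^{d-1}/4$ points over $\F_p$. Counting pairs of points, it contains $O(r^2p^{2d-4})$ of these lines, which is less than $4n^2/r^{d+1}$ for large $p$.
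\end{Remark}

The proof has two ingredients. The first replaces polynomial partitioning by interpolation with an additional variable for the slope of a line. The slope variable is due to Lewko \cite{Lew}, and Wronskians are used with it in \cite{PSTX} to discard exceptional incidences; we claim no novelty for this ingredient in the plane. We use a single slope in every dimension, and we use it to turn a sequence of configurations into a differential field. The second ingredient is the principle that chains of lines through general points of a variety sweep out subvarieties of bounded degree. In algebraic geometry this appears in work of Hwang \cite{Hwa}, based on the differentiation argument of Ein, K\"uchle and Lazarsfeld \cite{EKL}. We prove the version for differential fields that we need.

Since we pass to a limit, we obtain no explicit values for $K$ and $c$. We do not know the best degree bound in the definition of an admissible variety. We also leave open the following weakening of Conjecture \ref{conj}.

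\begin{Question}
Under the hypothesis of Conjecture \ref{conj}, must some hyperplane contain $\Omega(n/r^{d-2})$ of the points?
\end{Question}

\section{Proof of the main theorems}

Most of this section is devoted to the following proposition, from which Theorem \ref{thm:structure} follows by induction on the dimension.

\begin{Proposition}\label{prop}
For every $d\ge2$ there is $\gamma=\gamma_d>0$ with the following property. Let $(P,L)$ be a $(k,r)$-configuration in $\F^d$ with $k,r\ge1/\gamma$ and $kr\le p$. Suppose that
\begin{itemize}
\item[(a)] $\abs P\le\gamma kr^d$, or
\item[(b)] a non-zero polynomial of degree at most $\gamma r$ vanishes on $P$.
\end{itemize}
Then $(P,L)$ contains a $(\gamma k,\gamma r)$-configuration on whose points a non-zero polynomial of degree at most $d^d$ vanishes.
\end{Proposition}

An \emph{incidence} is a pair $(q,\ell)\in P\times L$ with $q\in\ell$. We often use the following standard fact; compare \cite[Lemma 2.8]{DviGop}.

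\begin{Lemma}\label{lem:refine}
Every non-empty set $S$ of incidences has a non-empty subset $S'$ such that each point occurring in $S'$ occurs at least $\abs S/(2\abs P)$ times, and each line occurring in $S'$ occurs at least $\abs S/(2\abs L)$ times.
\end{Lemma}

\begin{proof}
Repeatedly delete a point or line that occurs too few times, together with its pairs. Fewer than $\abs S$ pairs are lost.
\end{proof}

\subsection{Polynomials with a slope variable}\label{sec:slope}

Let $P$ and $L$ be finite sets of points and lines. After a generic linear change of coordinates, each $\ell\in L$ has a direction vector $v_\ell=(1,a_\ell,\dots)$, and lines that are not parallel have different \emph{slopes} $a_\ell$. Let $\ell(t)$ be the point of $\ell$ with first coordinate $t$.

Introduce a new variable $a$, put $b=x_2-ax_1$, and define
\[B(s,D)=\operatorname{span}\{x^\alpha a^ib^j\col\abs\alpha\le s,\ i+j\le D\}\subseteq\F[x_1,\dots,x_d,a]\]
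for positive integers $s,D$. We have $B(s,D)B(s',D')\subseteq B(s+s',D+D')$. The derivatives $\partial_i=\partial/\partial x_i$ preserve $B(s,D)$, and $\partial_a=\partial/\partial a$ maps it into $B(s+1,D)$.

For $G\in B(s,D)$ and a point $q$, the polynomial $G(q,a)\in\F[a]$ has degree at most $D$. We say that $G$ \emph{vanishes at $q$} if this is the zero polynomial. Similarly, with further variables $v=(v_1,\dots,v_d)$, a polynomial $H(x,v,a)$ \emph{vanishes at the incidence} $(q,\ell)$ if $H(q,v_\ell,a)$ is the zero polynomial. Differentiation along lines is given by
\[X=v_1\partial_1+\dots+v_d\partial_d.\]

\begin{Lemma}\label{lem:line}
Let $G\in B(s,D)$ and $\ell\in L$. The coefficient of $(a-a_\ell)^j$ in $G(\ell(t),a)$ has degree at most $s+j$ in $t$. If $G$ vanishes at $2s$ points of $\ell$, then $(a-a_\ell)^s$ divides $G(\ell(t),a)$.
\end{Lemma}

\begin{proof}
On $\ell$ we have $b=b_\ell-(a-a_\ell)t$ for a constant $b_\ell$, which gives the first claim. For the second, the coefficients with $j<s$ have degree less than $2s$ and have $2s$ roots.
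\end{proof}

Recall that linearly independent polynomials in one variable, of degree less than $p$, have non-zero Wronskian. Indeed, after a change of basis they are monic of distinct degrees, and the leading coefficient of the Wronskian is then the Vandermonde determinant of the degrees.

\begin{Lemma}\label{lem:tangent}
Let $H=\sum_{\abs\beta\le\mu}G_\beta v^\beta$ with $G_\beta\in B(s,D)$. Put $M=d\binom{\mu+d}d$, and assume $s\ge2M$ and $D<p$. If $H$ vanishes on a set $S$ of incidences, then $XH$ vanishes on $S$ with at most $2s\abs L+2M(D/s)\abs P$ exceptions.
\end{Lemma}

\begin{proof}
Discard the lines occurring fewer than $2s$ times in $S$. For any other line $\ell$, Lemma \ref{lem:line} shows that $(a-a_\ell)^s$ divides $H(\ell(t),v_\ell,a)$. Hence it divides the $t$-derivative $(XH)(\ell(t),v_\ell,a)$.

Now fix a point $q$. All the polynomials $(XH)(q,v_\ell,a)$ lie in the span $\Phi$ of the polynomials $(\partial_iG_\beta)(q,a)$, and $\dim\Phi\le M$. We may assume $\Phi\ne0$. The Wronskian of a basis of $\Phi$ is non-zero, has degree at most $MD$, and up to a scalar does not depend on the basis. Suppose that $(q,\ell)$ is a remaining pair and $(XH)(q,v_\ell,a)\ne0$. Including this polynomial in a basis, we see that the Wronskian has a root of order at least $s-M\ge s/2$ at $a_\ell$. The lines through $q$ have distinct slopes, so there are at most $2MD/s$ such $\ell$.
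\end{proof}

The next lemma says that a quotient whose derivatives vanish is constant along lines.

\begin{Lemma}\label{lem:constant}
Let $G_0,G_1\in B(s,D)$ with $2s+D<p$. Let $S$ be a set of incidences at each of which $G_0$ does not vanish, while
\[G_0\,\partial_aG_1-G_1\,\partial_aG_0\qquad\text{and}\qquad G_0\,XG_1-G_1\,XG_0\]
both vanish. Then $\lambda(q)=G_1(q,a)/G_0(q,a)$ belongs to $\F$ for every $q$ occurring in $S$. Moreover, after deleting at most $4s\abs L+(D/s)\abs P$ pairs from $S$, we have $\lambda(q)=\lambda(q')$ whenever $(q,\ell),(q',\ell)\in S$.
\end{Lemma}

\begin{proof}
The first claim holds because the Wronskian of $G_0(q,a)$ and $G_1(q,a)$ is zero. Delete the pairs $(q,\ell)$ for which $(a-a_\ell)^s$ divides $G_0(q,a)$; there are at most $D/s$ of them for each $q$. Then delete the lines that occur fewer than $4s$ times.

Let $\ell$ be a remaining line, and let $(a-a_\ell)^j$ be the largest power dividing $G_0(\ell(t),a)$. By the first deletion, $j<s$. For $i<j$, the coefficient of $(a-a_\ell)^i$ in $G_1(\ell(t),a)$ has $4s$ roots, since $G_1(q,a)=\lambda(q)G_0(q,a)$. By Lemma \ref{lem:line} it is zero.

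Let $g_0(t)$ and $g_1(t)$ be the coefficients of $(a-a_\ell)^j$ in $G_0(\ell(t),a)$ and $G_1(\ell(t),a)$. They have degree less than $2s$, and $g_0\neq0$. The coefficient of $(a-a_\ell)^{2j}$ in the restriction of $G_0\,XG_1-G_1\,XG_0$ to $\ell$ is $g_0g_1'-g_1g_0'$. It has $4s$ roots and degree less than $4s$, so it is zero. Thus $g_1=\lambda_\ell g_0$ for some $\lambda_\ell\in\F$. For $(q,\ell)\in S$ with $q=\ell(t)$, it follows that $\lambda(q)=\lambda_\ell$ unless $g_0(t)=0$. We delete the fewer than $2s$ pairs on $\ell$ for which this happens.
\end{proof}

\subsection{A lemma on differential fields}

The degree bound comes from the following lemma. One should think of $x$ as a general point of an $h$-dimensional variety, and of $v$ as the direction of a line through $x$ on that variety.

\begin{Lemma}\label{lem:field}
Let $E$ be a field of characteristic zero with commuting derivations $\delta_1,\dots,\delta_h$, where $h<d$. Let $x\in E^d$ be such that $(\delta_ix_j)_{i,j\le h}$ is the identity matrix. Let $E(v)=E(v_1,\dots,v_d)$ be a field extension with a derivation $X$ such that
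\[Xx=v,\qquad Xv=0,\qquad X|_E=v_1\delta_1+\dots+v_h\delta_h.\]
Then there is $Q\in E[y_1,\dots,y_d]$ of degree at most $d^d$ such that $Q(x)=0$, some coefficient of $Q$ equals $1$, and $X$ annihilates all coefficients of $Q$.
\end{Lemma}

\begin{proof}
Choose a transcendence basis $w$ of $E(v)$ over $E$ from among the $v_i$, and let $\Omega$ be an algebraic closure of $E(v)$. Each $\delta_i$ extends uniquely to $\Omega$ subject to $\delta_iw=0$, and the extensions commute. The unique extension of $X$ to $\Omega$ equals $\sum_{i\le h}v_i\delta_i$, since the two agree on $E(w)$.

Let $\fg$ be the $\Omega$-span of the $\delta_i$. It is closed under commutators, and its elements are determined by their values on $x_1,\dots,x_h$. Call $Y\in\fg$ \emph{straight} if $Y^2x_j=0$ for all $j\le d$. Thus $X$ is straight. Derivations act on vectors and polynomials over $\Omega$ coefficientwise.

Put $m=d^d$, and let $f=(x^\beta)_{\abs\beta\le m}$ be the vector of monomials in $x$. Pair a polynomial $Q=\sum_{\abs\beta\le m}\lambda_\beta y^\beta$ with a vector $g$ by $\langle Q,g\rangle=\sum\lambda_\beta g_\beta$, so that $\langle Q,f\rangle=Q(x)$. Let $O_N$ be the $\Omega$-span of the vectors $Z_1\cdots Z_jf$ with $0\le j\le N$ and $Z_i\in\fg$, and let $A_N=O_N^\perp$ be its annihilator among the polynomials of degree at most $m$. For any basis $Y_1,\dots,Y_h$ of $\fg$ consisting of commuting derivations, $O_N$ is spanned by the vectors $Y_1^{\alpha_1}\cdots Y_h^{\alpha_h}f$ with $\abs\alpha\le N$. Therefore
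\[\dim O_{dm}\le\binom{dm+d-1}{d-1}\le d^{d-1}\binom{m+d-1}{d-1}<\binom{m+d}{d},\]
and so $A_{dm}\ne0$.

We claim that for every straight $Y$,
\begin{equation}\label{eq:loss}
Y^iA_{N+m}\subseteq A_N\qquad\text{for all }i,N\ge0.
\end{equation}
We may assume $Y\ne0$, say $Yx_1\ne0$. Put $\tau=x_1/Yx_1$, so that $Y\tau=1$. The elements $Yx_j$ and $x_j-\tau Yx_j$ are annihilated by $Y$. A derivation in $\fg$ that annihilates these elements and $\tau$ annihilates $x$, and hence is zero. So we can choose $u_2,\dots,u_h$ among these elements such that, with $u_1=\tau$, the functionals $Z\mapsto Zu_i$ form a basis of $\fg^*$. Let $Y_1,\dots,Y_h$ be the dual basis. Then $Y_1=Y$, and the $Y_i$ commute because their commutators lie in $\fg$ and annihilate all the $u_j$.

Let $O$ be the span of the vectors $Y^iY_1^{\alpha_1}\cdots Y_h^{\alpha_h}f$ with $i\ge0$ and $\abs\alpha\le N$. Since $Y$ is straight, $Y^{m+1}f=0$, so the vectors with $i>m$ are zero. Hence $O_N\subseteq O\subseteq O_{N+m}$. The space $O$ is stable under $Y$, and by the Leibniz rule so is $O^\perp$. As $A_{N+m}\subseteq O^\perp\subseteq A_N$, this proves \eqref{eq:loss}.

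Next we build a chain of prime ideals in $\Omega[y_1,\dots,y_d]$, starting with $\fp_0=\{Q\col Q(x)=0\}$. If $\fp_j$ is not stable under some straight $Y$, put
\[\fp_{j+1}=\{Q\col Y^iQ\in\fp_j\text{ for all }i\ge0\}\subsetneq\fp_j.\]
This ideal is prime, being the kernel of the ring homomorphism $Q\mapsto\sum_i(Y^iQ)t^i/i!$ into the domain $(\Omega[y]/\fp_j)[[t]]$. By \eqref{eq:loss} and induction, $A_{jm}\subseteq\fp_j$. The ring $\Omega[y]$ has Krull dimension $d$, so the chain stops at some $j\le d$. The last ideal is stable under all straight derivations and contains $A_{dm}\ne0$. Consequently, the largest subspace $U\subseteq A_0$ that is stable under all straight derivations is non-zero.

Order the monomials in $y$, and let $Q$ be a member of the reduced echelon basis of $U$. Then $XQ$ lies in $U$ and is zero in every pivot position, so $XQ=0$. It remains to see that $Q$ has coefficients in $E$. Let $\sigma$ be any automorphism of $\Omega$ over $E$ that shifts each element of $w$ by an integer. By uniqueness of the extensions, $\sigma$ commutes with the $\delta_i$. It also fixes $x$, so conjugation by $\sigma$ permutes the straight derivations. Hence $\sigma U=U$ and $\sigma Q=Q$. Taking all shifts to be zero shows that the coefficients of $Q$ lie in $E(w)$. They are invariant under all integer shifts of $w$, so they lie in $E$.
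\end{proof}

\subsection{Proof of Proposition \ref{prop}}

Suppose that the proposition is false. Then for each large integer $\nu$ there is a counterexample with $\gamma=\nu^{-d-2}$. The data $\F,p,P,L,k,r$ depend on $\nu$, which we usually omit from the notation. Choose coordinates as in Section \ref{sec:slope}, and put $s=\lceil r/\nu\rceil$ and $D=\lceil kr/\nu^2\rceil$. As $\nu\to\infty$ we have
\begin{equation}\label{eq:scales}
s\to\infty,\qquad\frac sr\to0,\qquad\frac D{sk}\to0,\qquad\frac{s+D}p\to0.
\end{equation}

\medskip\noindent\emph{Step 1: interpolation.}
Some non-zero $G^*\in B(s,D)$ vanishes at all points of $P$. In case (b) this is clear. In case (a), the monomials in $x_1,x_3,\dots,x_d,a,b$ are linearly independent, so for large $\nu$
\[\dim B(s,D)\ge\binom{s+d-1}{d-1}\binom{D+2}2\ge\frac{(D+1)kr^d}{2(d-1)!\,\nu^{d+1}}>(D+1)\abs P,\]
while vanishing at a point imposes at most $D+1$ linear conditions.

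Choose $G^*$ of least degree in $x$. This degree is positive and at most $s+D<p$, so some $\partial_iG^*$ is non-zero. By minimality, the set $P'$ of points of $P$ at which $\partial_iG^*$ does not vanish is non-empty. Let $L'$ consist of the lines of $L$ with fewer than $2s$ points in $P\setminus P'$. If $q\in P'$ lies on $\ell\in L\setminus L'$, then $(a-a_\ell)^s$ divides the non-zero polynomial $(\partial_iG^*)(q,a)$ by Lemma \ref{lem:line}. This happens for at most $D/s$ lines through $q$. By \eqref{eq:scales}, $(P',L')$ is a $(k/2,r/2)$-configuration for large $\nu$. We replace $(P,L)$ by it, and we pass to a subsequence along which $i$ is constant. Now $G^*$ vanishes at every point of $P$, and $\partial_iG^*$ vanishes at none.

\medskip\noindent\emph{Step 2: passing to a limit.}
Let $\I_\nu$ be the set of incidences of the $\nu$-th configuration, and let $\I$ be the disjoint union of the $\I_\nu$. Call $S\subseteq\I$ \emph{negligible} if $\abs{S\cap\I_\nu}/\abs{\I_\nu}\to0$. Finitely many negligible sets cannot cover $\I$, so there is an ultrafilter $\mathcal U$ on $\I$ containing the complement of every negligible set. We have
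\begin{equation}\label{eq:many}
\abs{\I_\nu}\ge k\abs P/2\qquad\text{and}\qquad\abs{\I_\nu}\ge r\abs L/2.
\end{equation}
For a fixed integer $\mu$, Lemmas \ref{lem:tangent} and \ref{lem:constant} apply to $B(\mu s,\mu D)$ for all large $\nu$. By \eqref{eq:scales} and \eqref{eq:many}, their exceptional sets are negligible.

Let $R_0$ be the ring of sequences $G=(G_\nu)$ for which there is an integer $\mu$ such that $G_\nu\in B(\mu s,\mu D)$ for all $\nu$. It contains $x_1,\dots,x_d$. Put $R=R_0[v_1,\dots,v_d]$. The derivations $\partial_1,\dots,\partial_d,\partial_a$ and $X$ act on $R$ termwise. We say that $H\in R$ vanishes at an element of $\I_\nu$ if $H_\nu$ does, and we set
\[\fn=\{H\in R\col H\text{ vanishes on some set belonging to }\mathcal U\}.\]
This is a prime ideal, because $\mathcal U$ is an ultrafilter and $\F[a]$ is a domain. It contains no non-zero integer, because $p\to\infty$. Clearly $\partial_a\fn\subseteq\fn$, and Lemma \ref{lem:tangent} gives $X\fn\subseteq\fn$.

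Let $E_2$ be the fraction field of $R/\fn$, and let $E_1\subseteq E_2$ be the fraction field of the image of $R_0$. These fields have characteristic zero. Both $X$ and $\partial_a$ induce derivations of $E_2$, and $\partial_a$ preserves $E_1$. We denote the image of $H\in R$ by $\overline H$, omitting the bar on $x$ and $v$.

\medskip\noindent\emph{Step 3: the tangent derivations.}
Define
\[T=\Big\{\xi\in E_1^d\col\sum_j\xi_j\overline{\partial_jG}=0\text{ for all }G\in\fn\cap R_0\Big\}.\]
By Step 1 we have $G^*\in\fn$ and $\partial_iG^*\notin\fn$, so $h=\dim T$ is less than $d$. Each $\xi\in T$ defines a derivation $\delta_\xi$ of $E_1$ by $\delta_\xi\overline G=\sum_j\xi_j\overline{\partial_jG}$. The partial derivatives commute on $R_0$, so for $\xi,\eta\in T$ and $G\in R_0$ we get
\[[\delta_\xi,\delta_\eta]\overline G=\sum_j(\delta_\xi\eta_j-\delta_\eta\xi_j)\overline{\partial_jG},\qquad[\partial_a,\delta_\xi]\overline G=\sum_j(\partial_a\xi_j)\overline{\partial_jG}.\]
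Taking $G\in\fn\cap R_0$ shows that both commutators have the form $\delta_\zeta$ with $\zeta\in T$.

The space $T$ projects isomorphically onto some $h$ of the coordinates; for ease of notation we relabel these as the first $h$. Let $\delta_1,\dots,\delta_h$ be the derivations corresponding to the standard basis of $E_1^h$. Then $(\delta_ix_j)_{i,j\le h}$ is the identity matrix. The commutators $[\delta_i,\delta_j]$ and $[\partial_a,\delta_i]$ annihilate $x_1,\dots,x_h$, so they are zero. Since $X\fn\subseteq\fn$, the vector $v\in E_2^d$ satisfies the linear equations defining $T$. It therefore lies in the $E_2$-span of $T$, and
\[X|_{E_1}=v_1\delta_1+\dots+v_h\delta_h.\]

Let $E\subseteq E_1$ be the subfield generated by all $\delta_1^{\alpha_1}\cdots\delta_h^{\alpha_h}x_j$. It is stable under the $\delta_i$, and $E(v)$ is stable under $X$. Moreover $\partial_a$ annihilates $E$, because it annihilates $x$ and commutes with the $\delta_i$. Lemma \ref{lem:field} now gives $\lambda_\beta\in E$ for $\abs\beta\le d^d$, one of them equal to $1$, such that
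\[\sum_\beta\lambda_\beta x^\beta=0,\qquad X\lambda_\beta=0,\qquad\partial_a\lambda_\beta=0.\]

\medskip\noindent\emph{Step 4: returning to the configurations.}
Write $\lambda_\beta=\overline{G_\beta}/\overline G$ with $G,G_\beta\in R_0$, where $G\notin\fn$ and one of the $G_\beta$ equals $G$. There is a set $S\in\mathcal U$ on which $G$ never vanishes, while
\[\sum_\beta G_\beta x^\beta,\qquad G\,\partial_aG_\beta-G_\beta\,\partial_aG,\qquad G\,XG_\beta-G_\beta\,XG\]
all vanish. By Lemma \ref{lem:constant}, for large $\nu$ and each point $q$ occurring in $S\cap\I_\nu$, the polynomial
\[Q_q(y)=\sum_\beta\frac{G_\beta(q,a)}{G(q,a)}\,y^\beta\]
has coefficients in $\F$. It is non-zero, has degree at most $d^d$, and satisfies $Q_q(q)=0$. By the same lemma, after removing a negligible set from $S$ we have $Q_q=Q_{q'}$ whenever $(q,\ell),(q',\ell)\in S$.

The set $S$ still belongs to $\mathcal U$, so it is not negligible. Thus there is $\epsilon>0$ with $\abs{S\cap\I_\nu}\ge\epsilon\abs{\I_\nu}$ for infinitely many $\nu$. Apply Lemma \ref{lem:refine} to $S\cap\I_\nu$, and take a connected component of the resulting bipartite graph. By \eqref{eq:many}, its vertices form an $(\epsilon k/4,\epsilon r/4)$-configuration. All its points $q$ have the same polynomial $Q_q$, which therefore vanishes on all of them. Once $\nu^{-d-2}\le\epsilon/4$, this contradicts the choice of the $\nu$-th counterexample. \qed

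\subsection{Proof of Theorem \ref{thm:structure}}

By the degree of an algebraic set we mean the sum of the degrees of its irreducible components. We prove the following by induction on $j\ge0$: for every $\Delta$, the theorem holds with a constant $c=c(d,j,\Delta)$ for configurations whose points lie in an algebraic set $Z$ of dimension at most $j$ and degree at most $\Delta$. The theorem is the case $j=d$, $\Delta=1$. In this proof, ``bounded'' and ``large'' refer to $d$, $j$ and $\Delta$.

If $k$ is bounded, a single line with its points satisfies the conclusion with $e=1$. If $r$ is bounded, the whole configuration satisfies it with $e=d$. Indeed, put $\kappa=\lceil k\rceil$. We have $\abs P\ge\kappa$ because $r\ge2$, and any $\kappa$ points of $P$ lie on at least $\kappa^2-\binom\kappa2\ge k^2/2$ lines in total. So we may assume that $k$ and $r$ are large. For $j=0$ nothing is left to prove, since then $r\le\Delta$.

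As $r>\Delta$, B\'ezout's theorem places each line of $L$ in a component of $Z$. The lines in some component $W$ account for at least a $1/\Delta$ fraction of the incidences. By Lemma \ref{lem:refine}, after dividing $k$ and $r$ by $2\Delta$, we may assume that all lines lie in $W$. By induction we may assume $\dim W=j$. Since $k>1$, we have $j\ge2$.

Put $\gamma'=2^{-j-2}\gamma_j$. If $W$ is admissible, $\abs P\ge\gamma_jkr^j$ and $\abs L\ge\gamma'k^2r^{j-1}$, then we are done. In each remaining case we find a polynomial of bounded degree that does not vanish on $W$ but vanishes on the points of a subconfiguration, in which $k$ and $r$ have decreased by a bounded factor. Its zero set meets $W$ in a set of dimension less than $j$ and of bounded degree, so the induction hypothesis finishes the proof.

We use the standard properties of a generic linear map $\pi\colon\F^d\to\F^i$, where $2\le i\le d$. It is injective on $P$, sends the lines of $L$ to distinct lines, and creates no new incidences. If $i=j$, then $\pi(W)$ is dense. If $i=j+1$, then the closure of $\pi(W)$ is an irreducible hypersurface of degree $\deg W$.

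\smallskip\noindent\emph{Case 1: $\abs P<\gamma_jkr^j$.} Project to $\F^j$ and apply Proposition \ref{prop}(a). If $Q$ is the resulting polynomial, then $Q\circ\pi$ is as required.

\smallskip\noindent\emph{Case 2: $\abs L<\gamma'k^2r^{j-1}$.} Keep $\lceil r\abs L/k\rceil$ points of $P$, or all of $P$ if it has fewer. Each kept point is on at least $k$ lines, and together they have at least $r\abs L$ incidences. Lemma \ref{lem:refine} gives a $(k/2,r/2)$-configuration with at most $\lceil\gamma'kr^j\rceil\le\gamma_j(k/2)(r/2)^j$ points. We continue as in Case 1.

\smallskip\noindent\emph{Case 3: $\deg W>(j+1)^{j+1}$.} Here $j<d$. Project to $\F^{j+1}$. Since $\deg W\le\Delta\le\gamma_{j+1}r$, Proposition \ref{prop}(b) applies. The resulting polynomial $Q$ has degree less than $\deg W$, so $Q\circ\pi$ does not vanish on $W$.

\smallskip\noindent\emph{Case 4: $j=2$ and $W$ is not a plane.} Project to $\F^3$, and let $g$ be the irreducible polynomial defining the closure of $\pi(W)$. The lines on this surface through a smooth point lie in the tangent plane, so there are at most $\Delta<k$ of them. Hence all points of $\pi(P)$ are singular. Since $g$ is irreducible, it has a non-zero partial derivative $Q$, and $Q\circ\pi$ is as required. \qed

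\subsection{The consequences}

We now derive Theorems \ref{thm:main}, \ref{thm:bounds} and \ref{thm:question}. Let $c$ be the constant of Theorem \ref{thm:structure}. Note that $e=1$ can occur there only if $ck\le1$. Also, there are at most $n^2$ rich lines. So if their number is at least $Kn^2/r^{d+1}$, then $r^{d+1}\ge K$, and we may assume that $r$ is large.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $k=\frac K2(n/r^d+1)$. There are at least $r\abs L$ incidences, so Lemma \ref{lem:refine} gives a $(k,r/2)$-configuration, and $kr/2\le p$. By Theorem \ref{thm:structure}, an admissible variety of some dimension $e$ contains at least
\[ck\left(\frac r2\right)^e\ge\frac{cK}{2^{d+1}}\cdot\frac n{r^{d-e}}\]
points of $P$. Take $K>2^{d+1}/c$. Then $e\ne1$ because $ck>1$, and $e\ne d$ because $P$ has only $n$ points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bounds}]
Let $\Lambda>0$ be the number of $r$-rich lines. If $r<4$, use $\Lambda\le n^2\le n\,n_d$. Otherwise Lemma \ref{lem:refine} gives a $(k,r/2)$-configuration with $k=r\Lambda/(2n)$. By Theorem \ref{thm:structure}, either $ck\le1$, or $ck(r/2)^e\le n_e$ for some $e\ge2$. This is the first estimate.

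Let $I>0$ be the number of incidences. Lemma \ref{lem:refine} gives a $(k,\rho)$-configuration with $k=I/(2n)$ and $\rho=I/(2\abs L)$. Either $\rho<2$, or $ck\le1$, or $ck^2\rho^{e-1}\le l_e$ for some $e\ge2$. Solving each inequality for $I$ gives the second estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:question}]
Select $r$ points of $P$ on each line of $L$, and let $S$ be the resulting set of $r\abs L$ incidences. Put $k=r\abs L/(8n)$, so that $k\ge Kn/(8r^d)$. We remove points from $P$ in rounds. As long as the remaining points occur in at least $r\abs L/4$ pairs of $S$, Lemma \ref{lem:refine} gives a $(k,r/8)$-configuration among them. Theorem \ref{thm:structure} then gives an admissible variety $W_i$ of dimension $e_i$ containing at least $ck(r/8)^{e_i}$ remaining points, which we remove. When the process stops,
\[\sum_ir^{e_i}=O(n/k)=O(r^d/K).\]

Vanishing on an irreducible variety $W$ of dimension $e$ imposes at most $\deg W\cdot\binom{t+e}e$ linear conditions on polynomials of degree at most $t$ \cite{Cha}. So for large $K$, a non-zero polynomial $g$ of degree at most $r/4$ vanishes on all the $W_i$. A line of $L$ on which $g$ does not vanish contains at most $r/4$ removed points, and hence occurs in at least $3r/4$ pairs of $S$ with remaining points. There are fewer than $\abs L/3$ such lines, which proves the first claim.

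For the second claim we use the gradient argument of \cite{DviGop,HabSch}. Let $(P',L')$ be the $(ck,cr/8)$-configuration found in $W_1$. For large $K$ we have $ck(r/8)^d>n$, so $e_1<d$, and $W_1$ lies in a hypersurface of degree at most $d^d$. Let $f$ be a non-zero polynomial of least degree vanishing on $P'$. As $\deg f\le d^d<cr/8$, it vanishes on every line of $L'$. By minimality, $\nabla f(q)\ne0$ for some $q\in P'$. The tangent hyperplane at $q$ contains all lines of $L'$ through $q$, and hence at least $ck(r-1)\ge cr^2\abs L/(16n)$ points of $P$. Take $N=c/16$ and $K\ge1/N$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:counter}}

Put $H=2k^2r$, so that $H^3=r^4/k$. Let $\psi(u)=u_1u_3-u_2^2$ and
\[P_0=\{(u,\psi(u))\col u\in\{1,\dots,H\}^3\}\subset\R^4.\]

We first count rich lines. Since $\psi(1,t,t^2)=0$, the function $\psi$ is affine on every line of direction $(1,t,t^2)$, and such a line lifts to a line on the graph of $\psi$. Let $t$ be an integer with $k/2<t\le k$. The line in this direction through a point of $\{1,\dots,H/2\}^3$ contains at least $r$ points of $\{1,\dots,H\}^3$, and at most $H/t^2+1\le9r$. Hence the number of $r$-rich lines of $P_0$ is at least
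\[\frac k2\cdot\frac{(H/2)^3}{9r}=\frac{k\abs{P_0}}{144r}.\]

Next we count points on flats. The equation of a hyperplane of $\C^4$ pulls back to a non-zero polynomial of degree at most $2$ in $u$. By the Schwartz--Zippel lemma, the hyperplane contains at most $2H^2\le r^3/k$ points of $P_0$.

A $2$-flat of $\C^4$ either projects to a line in the $u$-space, or is the graph of an affine function over a plane $\Pi\subset\C^3$. In the first case it contains at most $H$ points of $P_0$. In the second case, $\psi$ is not affine on $\Pi$, because a non-degenerate ternary quadratic form does not vanish on a two-dimensional subspace. Parametrizing $\Pi$ by two of the coordinates, we see that the flat contains at most $2H\le r^2/k$ points of $P_0$.

Regard $\R^4$ as a subspace of $\R^d$. Since $\abs{P_0}=r^4/k$, we conclude that for every $e\ge2$, an $e$-flat of $\C^d$ contains at most $r^e/k$ points of $P_0$.

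Let $P$ be the union of $kr^{d-4}$ translates of $P_0$, where the coordinates of the translation vectors are algebraically independent over $\mathbb Q$. The translates are disjoint and have no rich line in common. So $P$ has $n=r^d$ points and at least
\[\frac{kn}{144r}=\frac k{288}\left(\frac{n^2}{r^{d+1}}+\frac nr\right)\]
$r$-rich lines. Any $d+1$ points from different translates are affinely independent, so a proper flat meets at most $d$ translates. For $1<e<d$, an $e$-flat therefore contains at most $dr^e/k=\frac dk\cdot\frac n{r^{d-e}}$ points of $P$. \qed

\end{document}
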